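\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
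\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\alph*)}
\begin{document}

\title{The Kodaira dimension of $\cA_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the moduli space $\cA_6$ of principally polarized abelian sixfolds has Kodaira dimension zero and that its slope is $7$.  This was the last dimension $g$ for which the Kodaira dimension of $\cA_g$ was unknown.  We evaluate Fourier--Jacobi coefficients on intermediate Jacobians of threefolds with four nodes.  Fixed nodes give the slope.  Letting one node move, which replaces a point class by the Casimir element of a Frobenius algebra, shows that every plurigenus is at most one.
\end{abstract}

\subjclass[2020]{Primary: 14K10; Secondary: 11F46, 14E08, 14J30, 14K30}
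\keywords{Moduli of abelian varieties, Kodaira dimension, Siegel modular form, slope, intermediate Jacobian, Frobenius algebra}

\maketitle
\tableofcontents

\section{Introduction}

The birational type of the moduli space $\cA_g$ of complex principally polarized abelian varieties changes as $g$ grows.  It is unirational for $g \le 5$ \cite{Cle83,Don84,MM83,Ver84} and of general type for $g \ge 7$ \cite{Tai82,Fre83,Mum83}.  Since the early 1980s, only the case $g=6$ has remained open.

The question can be phrased in terms of modular forms.  Let $M_{k,n}$ be the space of Siegel modular forms of weight $k$ for $\mathrm{Sp}_{12}(\Z)$ that vanish to order at least $n$ at the boundary.  The $m$-canonical forms on a smooth projective model of $\cA_6$ lie in $M_{7m,m}$.  The \emph{slope} $s(\cA_6)$ is the infimum of $k/n$ over all $k,n \ge 1$ with $M_{k,n} \ne 0$.  To our knowledge, the strongest earlier results are the following.
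\begin{enumerate}
  \item Farkas and Verra \cite{FV16} proved that $s(\cA_6) \ge 53/10$, by sweeping out the boundary with rational curves.
  \item Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO20} dominated $\cA_6$ by a Hurwitz space of covers with monodromy group $W(E_6)$.
  \item Dittmann, Salvati Manni, and Scheithauer \cite{DSS21} found a nonzero element of $M_{14,2}$, which gives a bicanonical form.  Hence $s(\cA_6) \le 7$ and $\kappa(\cA_6) \ge 0$.
\end{enumerate}
These results allow any Kodaira dimension between $0$ and $21$.  In the current paper we prove the following.

\begin{theo} \label{theo:main}
  Let $n \ge 1$.  Then $M_{k,n}=0$ for $k<7n$, and $\dim M_{7n,n} \le 1$.
\end{theo}

Together with \cite{DSS21}, this settles the question.

\begin{cor} \label{cor:main}
  We have $s(\cA_6)=7$ and $\kappa(\cA_6)=0$.  All plurigenera of $\cA_6$ are at most one, and the even ones are equal to one.
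\end{cor}

We start from the construction of \cite{FV16}.  The leading Fourier--Jacobi coefficient of a form in $M_{k,n}$ lives on the universal abelian fivefold.  A general abelian fivefold is the intermediate Jacobian of a hypersurface of bidegree $(2,2)$ in $\PP^2 \times \PP^2$ with four nodes.  On a pencil of such hypersurfaces, equipped with a homologically trivial cycle $Z$, the coefficient becomes a section of a line bundle of degree $10k+n(Z^2-77)$.  The bound $53/10$ corresponds to $Z^2=24$.  We find a sweeping family with $Z^2=7$, and this determines the slope.

At slope $7$ these pencils have degree zero, and a second ingredient is needed to bound the plurigenera.  This ingredient has a parallel in Savage's affine wreath product algebras \cite{Sav20}.  In that paper, the scalar in the crossing relation of the degenerate affine Hecke algebra is replaced by the Casimir element $t_{1,2}$ of a Frobenius algebra $F$.  Calculations survive this replacement because $t_{1,2}$ carries elements of $F$ from one tensor factor to the other.  A similar replacement occurs at a node.  Take $F$ to be the cohomology ring of the ambient fourfold.  A fixed node is a point class, and it changes the invariants of a family by integers.  A moving node is the class $t_{1,2}$, and the corrections become elements of $F$.  For a suitable cycle they add up to the class of a divisor none of whose multiples moves.  The underlying intersection theory is classical \cite{Ful98,FM94}, and moving nodes are familiar in enumerative geometry \cite{KP99}.

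The paper is organized as follows.  Section~\ref{sec:prelim} contains background on Jacobi forms and Frobenius algebras.  In Section~\ref{sec:threefolds} we study the four-nodal threefolds and compute the invariants of families with a moving node (Proposition~\ref{prop:moving}).  In Section~\ref{sec:slope} we use the difference of an elliptic quintic and a line to bound the slope (Theorem~\ref{theo:slope}).  In Section~\ref{sec:rigidity} we use rational quartics to prove uniqueness at slope $7$ (Theorem~\ref{theo:rigidity}) and deduce Theorem~\ref{theo:main}.  Section~\ref{sec:future} lists some open questions.

\section{Preliminaries} \label{sec:prelim}

We work over $\C$.  A \emph{node} is an ordinary double point.

\subsection{Siegel and Jacobi forms}

Write $e(x)=\exp(2\pi i x)$.  A Siegel modular form of degree six has Fourier coefficients $a(N)$, indexed by half-integral symmetric matrices $N$.  It vanishes to order at least $n$ if $a(N)=0$ whenever $N_{66}<n$.  Its Fourier--Jacobi expansion is then
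\[
  \sum_{m \ge n} \varphi_m(\tau,z)\, e(m\tau_{66}),
\]
where $\tau$ lies in the Siegel half-space of degree five and $z \in \C^5$.  Let $J_{k,n}$ be the space of coefficients $\varphi_n$ of elements of $M_{k,n}$.  We have an exact sequence
\begin{equation} \label{eq:FJ}
  0 \to M_{k,n+1} \to M_{k,n} \to J_{k,n} \to 0.
\end{equation}
Each $\varphi \in J_{k,n}$ is a Jacobi form of weight $k$ and index $n$.  Since $a(UNU^t)=\pm a(N)$ for $U \in \mathrm{GL}_6(\Z)$, we also have
\begin{equation} \label{eq:Jacobi}
  \varphi(\tau,-z) = \pm\varphi(\tau,z)
  \qquad \text{and} \qquad
  e(\tau_{55})^n \text{ divides } \varphi.
\end{equation}

\subsection{Jacobi forms on families of threefolds}

\begin{defin}[Lefschetz family]
  A \emph{Lefschetz family} is a morphism $f \colon \cY \to T$ from a smooth projective fourfold onto a smooth curve with the following properties.  The smooth fibers have $h^{3,0}=0$ and $h^{2,1}=5$.  Each singular fiber has exactly one singular point, which is a node with primitive vanishing cycle.
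\end{defin}

Let $\Delta_T \subseteq T$ be the set of singular values, and let $\cJ \to T$ be the N\'eron model of the family of intermediate Jacobians.  The local monodromies are primitive transvections, so $\cJ$ is semiabelian with connected fibers.  Let $\EE$ be its Hodge bundle, and put
\[
  \lambda = \deg \EE, \qquad \delta = |\Delta_T|.
\]
Let $\cB$ be the line bundle on $\cJ$ obtained by restricting the Poincar\'e biextension to the diagonal.  On a smooth fiber it is symmetric, of class $2\Theta$.

Suppose $Z$ is a codimension two cycle on $\cY$ that is homologically trivial on the smooth fibers.  Its normal function is admissible, and so is an algebraic section $P_Z$ of $\cJ$ \cite{Sai96}.  The next lemma is standard (see \cite{Hai90} for the relation between biextensions and heights).  We include the argument to fix the normalization.

\begin{lem} \label{lem:degree}
  Every $\varphi \in J_{k,n}$ defines a section $\tilde\varphi$ of $(\det\EE)^k \otimes \cB^n \otimes \cO(-n\Delta_T)$ on $\cJ$.  Moreover, $\deg P_Z^*\cB = Z^2$.  Thus $P_Z^*\tilde\varphi$ is a section of a line bundle of degree
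  \begin{equation} \label{eq:degree}
    k\lambda + n(Z^2-\delta).
  \end{equation}
\end{lem}

\begin{proof}
  Away from $\Delta_T$, the first statement is the transformation law of $\varphi$.  Near a point of $\Delta_T$, choose a symplectic basis in which the monodromy is $\tau_{55} \mapsto \tau_{55}+1$.  Then $e(\tau_{55})$ is a local parameter on $T$, and the other entries of $\tau$ are holomorphic.  The torus with coordinates $e(z_j)$ uniformizes $\cJ$ and trivializes $\cB$ and $\EE$.  So the first statement follows from \eqref{eq:Jacobi}.

  In this trivialization, the canonical metric of $\cB$ is $\exp(-4\pi\, y^t (\operatorname{Im}\tau)^{-1} y)$, where $y=\operatorname{Im} z$.  It is continuous across $\Delta_T$, so $\deg P_Z^*\cB$ is the integral of its curvature.  That integral is, up to a universal sign, the cup square of the class of $P_Z$ in $H^1(T,R^3f_*\Q)$.  The vanishing cycles are nonzero, so $R^4f_*\Q$ is a local system and $[Z]$ vanishes on every fiber.  The class of $P_Z$ is the Leray component of $[Z]$, and so its cup square is $\pm Z^2$.  The signs agree, since both the curvature and the square of a primitive real $(2,2)$-class are nonnegative.
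\end{proof}

The construction of $\tilde\varphi$ is local.  It applies equally over a smooth base of any dimension, when the nodal fibers lie over a smooth divisor and the total space is smooth.

\subsection{Frobenius algebras} \label{subsec:Frobenius}

Let $F$ be a commutative graded Frobenius algebra, with trace $\tr$, basis $B$, and dual basis $\{b^\vee\}$.  For $f \in F$, write $f_1=f\otimes 1$ and $f_2=1\otimes f$.  As in \cite[\S3]{Sav20}, put $t_{1,2}=\sum_{b\in B} b_1b_2^\vee$.  Then
\begin{equation} \label{eq:teleport}
  f_1t_{1,2}=t_{1,2}f_2,
  \qquad
  (\tr\otimes\id)(t_{1,2}f_2)=f.
\end{equation}

We use this for $F=H^*(W,\Q)$ and $\tr=\int_W$, where $W$ is a smooth projective fourfold without odd cohomology.  Then $t_{1,2}$ is the class of the diagonal.  Let $\beta$ be the blow-up of $W\times W$ along the diagonal, with exceptional divisor $E$, and let $K=K_W$.  The usual Segre class formulas give
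\begin{equation} \label{eq:E}
  \begin{gathered}
    f_1E=Ef_2, \qquad \beta_*E=\beta_*E^2=\beta_*E^3=0, \\
    \beta_*E^4=-t_{1,2}, \qquad \beta_*E^5=t_{1,2}K_2.
  \end{gathered}
\end{equation}
The fiber of this blow-up over a point $p$ of the second factor is $\Bl_pW$.

\section{Threefolds with four nodes} \label{sec:threefolds}

\subsection{The ambient fourfolds}

Let $u_1,u_2,u_3\in\PP^2$ be the coordinate points, let $u_4=(1:1:1)$, and put $w_i=(u_i,u_i)\in\PP^2\times\PP^2$.  Let $h_1,h_2$ be the two hyperplane classes.  From now on,
\[
  W=\Bl_{w_1,w_2,w_3}(\PP^2\times\PP^2), \qquad H=h_1+h_2-E_1-E_2-E_3.
\]
Then $W$ is toric and $K_W=-3H$.  If $a_i$ and $b_j$ are coordinates on the two planes, the sections $x_{ij}=a_ib_j$, $i\ne j$, of $H$ define a birational morphism from $W$ to the Perazzo cubic
\[
  \Pi=\{x_{12}x_{23}x_{31}=x_{21}x_{32}x_{13}\}\subseteq\PP^5.
\]
The nine toric divisors map onto $3$-planes, so this morphism is small.  The singular locus of $\Pi$ consists of nine lines.  We identify the smooth locus of $\Pi$ with its preimage $W^\circ\subseteq W$.

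For $p\in W^\circ$, put
\[
  X_p=\Bl_pW, \qquad L=H-E.
\]
Then $K_{X_p}=-3L$.  The system $|L|$ is free of base points and defines the projection of $\Pi$ from $p$.  We have $h^0(L)=5$ and $h^0(2L)=16$.  For $p$ in the open torus, $X_p$ is isomorphic to $X:=X_{w_4}$.  On $X$ we write $E_4=E$, we let $\pi\colon X\to\PP^4$ be the morphism given by $|L|$, and we put $\PP^{15}=|2L|$.

\begin{lem} \label{lem:X}
  \begin{enumerate}
    \item \label{item:small} The map $\pi$ is the composite of a small birational morphism $X\to\bar X$ and a double cover $\bar X\to\PP^4$ branched along a quartic.
    \item \label{item:rank} The differential of $\pi$ has rank at least two everywhere, and at least three outside a finite set.
  \end{enumerate}
\end{lem}

\begin{proof}
  The degree of $\pi$ is $L^4=2$.  A curve contracted by $\pi$ is either contracted in $\Pi$ or maps to a line through $w_4$.  By the torus action, $w_4$ is a general point of $\Pi$, so these lines sweep out a surface.  Thus the Stein factorization is small.  Since $K_X=-3L$, the branch divisor is a quartic.

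  Each $E_i$ is embedded by $\pi$.  At a point $(a,b)$ outside the $E_i$, the rank of $d\pi$ is the dimension of the span of the four vectors $u_i\otimes u_i$ in $(\C^3/a)\otimes(\C^3/b)$.  The nonzero ones among these are points of a quadric surface.  There are at least two distinct such points, and three distinct ones never lie on a ruling, since no three $u_i$ are collinear.  So the rank is at least two, and equals two only if there are just two distinct points.  This forces both $a$ and $b$ to be intersection points of lines joining the $u_i$.
\end{proof}

The variety $\bar X$ is the Coble fourfold (see \cite{CKS20}).  It has an equation $y^2=\text{quartic}$, and $|2L|$ is spanned by $y$ and the quadrics of $\PP^4$.  In particular, $|2L|$ embeds $\bar X$.  Let $\Exc\subseteq X$ be the preimage of $\Sing\bar X$.  It has dimension at most two, and the covering involution $\iota$ is biregular on $X\setminus\Exc$.

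\subsection{Pencils}

The members of $\PP^{15}$ correspond to hypersurfaces of bidegree $(2,2)$ that are singular at $w_1,\dotsc,w_4$.  A general one is a conic bundle whose discriminant is a sextic with four nodes.  Its intermediate Jacobian is the Prym variety attached to the normalization of this sextic \cite{Bea77}.  Farkas and Verra show that a general \'etale double cover of a genus six curve arises in this way.  Since the Prym map to $\cA_5$ is dominant, we have the following.

\begin{theo}[\cite{FV16}] \label{theo:FV}
  The smooth members $Y\in\PP^{15}$ have $h^{3,0}=0$ and $h^{2,1}=5$, and the map $\PP^{15}\dashrightarrow\cA_5$, $Y\mapsto J(Y)$, is dominant.
\end{theo}

The numbers in the next proposition can also be read off from \cite{FV16}.

\begin{prop} \label{prop:pencil}
  Outside a closed subset of codimension two in $\PP^{15}$, the singular members form an irreducible divisor, and each has a single node with primitive vanishing cycle.  A general pencil is a Lefschetz family with $\lambda=10$ and $\delta=77$.  For smooth $Y$ we have $H_2(Y,\Z)\cong H_2(X,\Z)$.
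\end{prop}

\begin{proof}
  Being singular at a point where $d\pi$ has rank $r$ imposes at least $r+1$ conditions.  By Lemma~\ref{lem:X}\ref{item:rank}, the members that are singular somewhere on $\Exc$ have codimension at least two.  The other singular members lie in the dual variety of $\bar X$.  This is irreducible, and if it is a divisor then its general member has a single node, by biduality.

  Let $Y$ be a general member of a general pencil with base surface $B$, and let $\cY=\Bl_BX$.  The maps from $X$ and $Y$ to $\bar X$ are semismall onto their images, so the Lefschetz hyperplane theorem applies \cite[Part~II, \S1.1]{GM88}.  Thus $H_2(Y)\cong H_2(X)$, the map $H_2(B)\to H_2(Y)$ is onto, and $B$ is simply connected.  We have $K_B=L|_B$, so $K_B^2=8$, and $p_g(B)=5$ by Kawamata--Viehweg vanishing.  Hence the topological Euler characteristics of $X$, $B$, and $Y$ are $21$, $64$, and $4$.  Therefore $\delta=21+64-2\cdot4=77$.

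  The quotient of $H_3(Y,\Z)$ by the vanishing cycles is $H_3(\cY\setminus Y)$.  It sits in the Gysin sequence
  \[
    H_4(\cY)\to H_2(Y)\to H_3(\cY\setminus Y)\to H_3(\cY)=0.
  \]
  The first map is onto, because $H_2(B)\to H_2(Y)$ is.  So the vanishing cycles generate $H_3(Y,\Z)$.  They are conjugate up to sign, and hence primitive.

  Finally, by \cite{Zuc79}, $H^0(\PP^1,\EE(-2))=H^{3,1}(\cY)$, and $H^1(\PP^1,\EE(-2))$ is a Hodge component of $H^2(\PP^1,R^3f_*\C)=0$.  Thus $\lambda-5=h^{3,1}(\cY)=p_g(B)=5$.
\end{proof}

\subsection{Residues}

Let $p\in W^\circ$, and let $Y\in|2L|$ be a smooth divisor in $X_p$.  All such $Y$ are deformation equivalent.  Since $K_Y=-L$, we have $\Omega^2_Y=T_Y(-L)$.  The normal bundle sequence of $Y$ gives the residue map
\begin{equation} \label{eq:residue}
  H^0(X_p,L)\to H^0(Y,L)\to H^1(Y,\Omega_Y^2).
\end{equation}
The second part of the following lemma is the normal bundle method of \cite{Wel81}.

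\begin{lem} \label{lem:residue}
  \begin{enumerate}
    \item \label{item:residue} The map \eqref{eq:residue} is an isomorphism.
    \item \label{item:AJ} Let $C\subseteq Y$ be a smooth curve such that $H^1(N_{C/Y})=0$ and $H^0(X_p,L)\to H^0(C,L)$ is bijective.  Then the differential $H^0(N_{C/Y})\to T_0J(Y)$ of the Abel--Jacobi map has rank $5-h^0(N_{C/X_p}(-L))$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We have $H^0(T_{X_p}(-L))\subseteq H^0(T_{\PP^2\times\PP^2}(-1,-1))=0$ and $H^1(T_{X_p}(-3L))=H^1(\Omega^3_{X_p})=0$.  So $H^0(T_{X_p}(-L)|_Y)=0$, and \eqref{eq:residue} is injective.  Both sides have dimension five.

  The transpose of the differential in \ref{item:AJ} is the natural map
  \[
    H^1(T_Y(-L))\to H^1(N_{C/Y}(-L))=H^0(N_{C/Y})^\vee.
  \]
  By naturality, its composite with \eqref{eq:residue} is restriction to $C$ followed by the coboundary of
  \[
    0\to N_{C/Y}(-L)\to N_{C/X_p}(-L)\to\cO_C(L)\to0.
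  \]
  Since $H^0(N_{C/Y}(-L))=H^1(N_{C/Y})^\vee=0$, the kernel is $H^0(N_{C/X_p}(-L))$.
\end{proof}

\subsection{Moving a node}

Let $\cN$ be the variety of pairs $(p,Y)$, where $p\in W^\circ$ and $Y\in|2L|$ is a divisor in $X_p$.  It is a $\PP^{15}$-bundle over $W^\circ$.  Let $\cN^\circ\subseteq\cN$ be the open set where either $Y$ is smooth, or $p$ lies in the torus and $Y$ is one of the nodal members in Proposition~\ref{prop:pencil}.  Its complement has codimension at least two, since the general member over every $p$ is smooth.  Let $\Delta\subseteq\cN^\circ$ be the divisor of nodal members.

\begin{defin}[Good morphism]
  A morphism from a smooth variety to $\cN$ is \emph{good} if the preimage of $\cN\setminus\cN^\circ$ has codimension at least two and $\Delta$ pulls back to a reduced divisor.
\end{defin}

A morphism to $\cN$, or to its fiber $\PP^{15}$, is good if it is smooth outside codimension two.  By generic smoothness, a good morphism remains good on a general fiber of any morphism, on a general member of a free linear system, and on a general line when the source is a projective space.

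Let $T\to\cN$ be a good morphism from a smooth projective curve, and let $p\colon T\to W^\circ$ be its first component.  Let $\cX\to T$ be the blow-up of $W\times T$ along the graph of $p$.  We obtain a Lefschetz family $\cY\subseteq\cX$, of class $2H-2E+\xi$ for some divisor class $\xi$ on $T$.  We also write $\xi$ for its degree, and we put $\eta=\deg p^*H$.

\begin{prop} \label{prop:moving}
  The family $\cY\to T$ has $\lambda=10\xi-\eta$ and $\delta=77\xi-8\eta$.
\end{prop}

\begin{proof}
  We use the notation of Section~\ref{subsec:Frobenius}, with classes on the second factor pulled back along $p$.  Put $D=2H$.  The number of nodes is the top Chern class of the bundle of relative $1$-jets:
  \[
    \delta=\int_{\cX}c_5\big((\Omega_{\cX/T}+\cO)\otimes\cO(D_1+\xi-2E)\big).
  \]
  Let $\Omega_1$ and $\Omega_2$ be the two pullbacks of $\Omega_W$.  By \cite[\S15.4]{Ful98}, in $K$-theory we have
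  \[
    \Omega_{\cX/T}+\cO=\Omega_1-\Omega_2+\Omega_2(E)+\cO(-E).
  \]
  Expand the integrand in powers of $E$.  The constant term contributes $c\xi$, for a number $c$ independent of the family.  In the other terms, \eqref{eq:E} lets us move every element of $F$ to the second factor.  Then $\Omega_1-\Omega_2$ cancels.  Put $s=D_2+\xi$.  Products of two divisor classes from $T$ vanish, so these terms add up to
  \[
    \big(E^4-E^3(K_2+4s)\big)(s-3E)=-3E^5+E^4(13s+3K_2).
  \]
  By \eqref{eq:E}, this pushes forward to $-t_{1,2}(13s+6K_2)$.  Now \eqref{eq:teleport} gives
  \[
    \delta=(c-13)\xi-\deg p^*(13D+6K).
  \]
  Here $13D+6K=8H$, and $c-13=77$ by Proposition~\ref{prop:pencil}.

  The source of the residue map is the direct image of $\cO(K_{\cX/T}+2\cY)$.  This is the kernel of $H^0(W,H)\otimes\cO_T\to p^*\cO(H)$, twisted by $2\xi$, and it has degree $10\xi-\eta$.  By Lemma~\ref{lem:residue}\ref{item:residue}, it is isomorphic to $\EE$ away from $\Delta_T$.  The determinant of the residue map has some order $c'$ along the irreducible divisor $\Delta$, so that $\lambda=10\xi-\eta+c'\delta$.  A general pencil shows that $c'=0$.
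\end{proof}

Suppose a fixed smooth curve $C$ lies in every member of such a family, and that either $p$ is constant or $C\subseteq W$ avoids $p(T)$.  Put $S_C=C\times T\subseteq\cY$.  Its self-intersection is the degree two part of $c(N_{C/X_p})/(1+2L+\xi)$.  Since $\deg N_{C/X_p}=3L\cdot C+2g(C)-2$, we obtain
\begin{equation} \label{eq:self}
  S_C^2=\big(L\cdot C+2-2g(C)\big)\xi.
\end{equation}

\section{The slope} \label{sec:slope}

In this section the nodes are fixed.  We record the class of a curve in $X$ by its degrees $(h_1,h_2;E_1,\dotsc,E_4)$.

We will use the following observation twice.  Suppose $\pi$ maps $C\subseteq X\setminus\Exc$ isomorphically onto a projectively normal curve cut out by quadrics.  Then $C$ is cut out by members of $|2L|$, namely those quadrics and one section $y-q$ with $q$ a quadric.  So, among the members containing $C$, those singular at a given point of $C$ have codimension three.

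\subsection{Elliptic quintics}

\begin{lem} \label{lem:quintic}
  There is a nonempty smooth irreducible open subset $\cG$ of the Hilbert scheme of $X$ whose points are elliptic curves $\Gamma\subseteq X\setminus\Exc$ of class $(6,3;1,1,1,1)$ such that
  \begin{equation} \label{eq:quintic}
    H^0(X,L)\xrightarrow{\ \cong\ }H^0(\Gamma,L)
    \qquad\text{and}\qquad
    H^0(N_{\Gamma/X}(-L))=0.
  \end{equation}
\end{lem}

\begin{proof}
  Take an elliptic curve $\Gamma$ and divisor classes $A,A'$ of degree three with $2(A-A')\not\sim0$.  Map $\Gamma$ onto a smooth conic in the first plane by a free pencil in $|A'|$, and embed it in the second plane by $|A|$.  Choose four general points $x_i\in\Gamma$, and choose coordinates so that $x_i\mapsto w_i$.  The resulting curve in $X$ has the stated class, and $L|_\Gamma=2A'+A-\sum x_i$.

  The tangent bundle of the first plane pulls back to $\cO(3A')^{\oplus2}$.  By the Euler sequence, the forms of bidegree $(1,1)$ vanishing on $\Gamma$ make up $H^0(\cO(A-A'))^{\oplus2}=0$.  This gives the first condition.

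  Near $\Gamma$, the second projection is a smooth morphism from $X$ to $\Bl_{u_1,\dotsc,u_4}\PP^2$.  Its relative tangent bundle is the tangent bundle of the first plane twisted by $-\sum E_i$.  The image of $\Gamma$ has normal bundle $\cO(3A-\sum x_i)$.  So we have an exact sequence
  \[
    0\to\cO(A'-A)^{\oplus2}\to N_{\Gamma/X}(-L)\to\cO(2A-2A')\to0.
  \]
  Hence $N_{\Gamma/X}(-L)$ has no cohomology.  It follows that $N_{\Gamma/X}$ is globally generated and has $H^1=0$.  Thus the Hilbert scheme is smooth at $\Gamma$, and a general deformation avoids $\Exc$.  The conditions \eqref{eq:quintic} are open.
\end{proof}

For $\Gamma\in\cG$, the curve $\pi(\Gamma)$ is an elliptic normal quintic.  So the variety $\cI_1$ of pairs $(Y,\Gamma)$ with $\Gamma\subseteq Y$ is a $\PP^5$-bundle over $\cG$.  If $Y$ is smooth along $\Gamma$, then
\[
  H^1(N_{\Gamma/Y})^\vee=H^0(N_{\Gamma/Y}(-L))\subseteq H^0(N_{\Gamma/X}(-L))=0.
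\]
Therefore $\cI_1\to\PP^{15}$ is smooth at every such pair.

\subsection{Lines}

For general $b\in\PP^2$, the plane $\PP^2\times\{b\}$ meets $\Exc$ in a finite set, and $\pi$ maps it isomorphically onto a plane $\Lambda\subseteq\PP^4$.  Put $\tilde\Lambda=\iota\big((\PP^2\times\{b\})\setminus\Exc\big)$.  This is a copy of $\Lambda$ with finitely many points removed, so sections of $2L$ restrict to conics on it.

Let $\cL$ be the family of curves $\ell=\iota(\ell')$, where $\ell'$ is a line in such a plane $\PP^2\times\{b\}$ that avoids $\Exc$.  Since $\ell+\ell'$ has class $L^3=(3,3;1,1,1,1)$, the curve $\ell$ has class $(2,3;1,1,1,1)$.  Its normal bundle is $\cO(1)\oplus\cO^{\oplus2}$, where $\cO(1)=N_{\ell/\tilde\Lambda}$.  Let $\cI_2$ be the variety of pairs $(Y,\ell)$ with $\ell\subseteq Y$.  It is a $\PP^{12}$-bundle over $\cL$.

\begin{lem} \label{lem:line}
  The map $\cI_2\to\PP^{15}$ is smooth outside codimension two.
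\end{lem}

\begin{proof}
  The members singular somewhere on $\ell$ have codimension two.  For the others, $N_{\ell/Y}\subseteq N_{\ell/X}$ has rank two and degree $-1$.  So $H^1(N_{\ell/Y})\ne0$ only if $N_{\ell/Y}$ contains $\cO(1)$.  This means that the conic cut on $\tilde\Lambda$ contains $2\ell$, which is two linear conditions.
\end{proof}

\begin{lem} \label{lem:finite}
  Let $\Gamma\in\cG$, and let $\ell\in\cL$ be general.  Then $\Gamma\cap\ell=\varnothing$, and only finitely many $Y\supseteq\Gamma\cup\ell$ are singular at a point of $\Gamma$.
\end{lem}

\begin{proof}
  For general $b$, the plane $\Lambda$ is disjoint from $\pi(\Gamma)$.  We claim that no quadric contains both.  Such a quadric would be $l_1m_1+l_2m_2$, where $\Lambda=\{l_1=l_2=0\}$.  The forms $l_1,l_2$ have no common zero on $\pi(\Gamma)$, so $(m_1,m_2)$ is a constant multiple of $(l_2,-l_1)$ there.  Since $\pi(\Gamma)$ spans $\PP^4$, the quadric is zero.  The quadrics form a hyperplane in $|2L|$, so at most one $Y\supseteq\Gamma$ contains $\tilde\Lambda$.

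  Fix $x\in\Gamma$.  The members containing $\Gamma$ and singular at $x$ form a plane in $\PP^{15}$.  Projection from $\pi(x)$ maps $\Gamma$ to an elliptic quartic in $\PP^3$, and this plane contains the cones over the pencil of quadrics through the quartic.  The base scheme of this pencil on $\Lambda$ is a plane section of a smooth curve, so it is finite and curvilinear.  Hence the pencil contains a smooth conic.

  Letting $x$ vary, we see that the members that are singular on $\Gamma$ and do not cut a smooth conic on $\tilde\Lambda$ form a set of dimension at most two.  With at most one exception, each of them contains at most two lines of $\tilde\Lambda$.  So a general line of $\tilde\Lambda$ lies on finitely many of them.
\end{proof}

\subsection{A sweeping family}

Let $\cP$ be the variety of triples $(Y,\Gamma,\ell)$ with $\Gamma\cup\ell\subseteq Y$, where $(\Gamma,\ell)$ lies in a sufficiently small dense open subset of $\cG\times\cL$.  It is a projective bundle over that subset, with fibers of dimension at least $15-10-3=2$.  It is also open in $\cI_1\times_{\PP^{15}}\cI_2$.

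By Lemma~\ref{lem:finite}, $\cP\to\cI_2$ is smooth outside codimension two.  By Lemma~\ref{lem:line}, the same is then true of $\cP\to\PP^{15}$ and $\cP\to\cI_1$.  In particular, $\cP\to\PP^{15}$ is good and $\cP\to\cI_1$ is dominant.

Define codimension two cycle classes on $X$ by
\[
  S=-h_1^2+h_1h_2+h_2^2, \qquad Z_0=h_1^2-h_1h_2+h_2^2.
\]
We have $S^2=S\cdot Z_0=-1$.  The curve class $S\cdot Y$ is $(4,0;0,0,0,0)$, and $Z_0\cdot Y$ is numerically trivial.  By Proposition~\ref{prop:pencil}, both $\Gamma-\ell-S|_Y$ and $Z_0|_Y$ are homologically trivial on a smooth $Y$.

\begin{prop} \label{prop:sweep}
  \begin{enumerate}
    \item \label{item:dominant} The assignment $(Y,\Gamma,\ell)\mapsto\big(J(Y),\AJ(\Gamma-\ell-S|_Y)\big)$ is a dominant map from $\cP$ to the universal abelian fivefold.
    \item \label{item:seven} A general line in a general fiber of $\cP\to\cG\times\cL$ is a Lefschetz family.  The cycle $Z=S_\Gamma-S_\ell-S$ on it satisfies
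    \[
      \lambda=10,\qquad \delta=77,\qquad Z^2=7,\qquad Z\cdot Z_0=1.
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  By Theorem~\ref{theo:FV}, $J(Y)$ is general.  With $Y$ and $\ell$ fixed, the Abel--Jacobi map in the variable $\Gamma$ has rank five, by Lemma~\ref{lem:residue}\ref{item:AJ} and \eqref{eq:quintic}.  This proves \ref{item:dominant}.

  The line in \ref{item:seven} is good, with $\xi=1$ and $\eta=0$.  By \eqref{eq:self}, $S_\Gamma^2=5$ and $S_\ell^2=3$.  These two surfaces are disjoint.  They map to curves in $X$, so they are orthogonal to $S$ and $Z_0$.  Hence $Z^2=5+3-1$ and $Z\cdot Z_0=-S\cdot Z_0=1$.
\end{proof}

\begin{theo} \label{theo:slope}
  If $k<7n$, then $J_{k,n}=0$.
\end{theo}

\begin{proof}
  On the lines of Proposition~\ref{prop:sweep}\ref{item:seven}, the degree \eqref{eq:degree} is $10(k-7n)<0$.  So every $\varphi\in J_{k,n}$ vanishes on them.  By Proposition~\ref{prop:sweep}\ref{item:dominant}, $\varphi=0$.
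\end{proof}

\section{Rigidity} \label{sec:rigidity}

In this section $k=7n$.  We construct a divisor in the universal abelian fivefold.  We then show that restriction to it is injective on $J_{7n,n}$, and that any two restrictions are proportional.

\subsection{Rational quartics}

Let $G\subseteq\PP^2\times\PP^2$ be the graph of a projective transformation, and let $R\subseteq G$ be a smooth conic.  The curve $R$ determines $G$.  Its normal bundle is
\[
  N_R=\cO(4)\oplus\cO(3)^{\oplus2}, \qquad\text{where } \cO(4)=N_{R/G}.
\]
The group $\mathrm{PGL}_3\times\mathrm{PGL}_3$ acts transitively on these curves, which form an open subset of the Hilbert scheme.  We may therefore either fix the points $w_i$ and take $R$ general, or fix $R$ and take the $w_i$ general.  We use both viewpoints.

Suppose a hypersurface $Y$ of bidegree $(2,2)$ contains $R$ and is smooth along it.  Then $N_{R/Y}\subseteq N_R$ has rank two and degree two, so it has nonzero $H^1$ only if it contains $\cO(4)$.  Thus
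\begin{equation} \label{eq:unobstructed}
  H^1(N_{R/Y})=0 \quad\text{unless $Y$ is tangent to $G$ along all of $R$.}
\end{equation}

Now let $R$ be general with respect to $w_1,w_2,w_3$.  The forms of bidegree $(1,1)$ vanishing on $G$ make up a space of dimension three, so none of them vanishes at all three points.  Hence $H^0(W,H)\to H^0(G,\cO(2))$ is bijective.  So $G$ is a Veronese surface in $\Pi\subseteq\PP^5$, and $R$ is its section by a general hyperplane $\{x_0=0\}$.  In particular, $R\subseteq W^\circ$ is a rational normal quartic.

The cubic threefold $V=\Pi\cap\{x_0=0\}$ is irreducible, is smooth along $R$, and meets $\Sing\Pi$ in a finite set.  It differs from the secant variety $\Sec R$, which is a cubic singular along $R$.

\subsection{A family with a moving node}

Let $W'=\Bl_RW$, with exceptional divisor $E_R$.  The system $|2H-E_R|\cong\PP^{11}$ consists of the quadrics of $\PP^5$ containing $R$.  These embed $\Bl_R\PP^5$ away from the strict transform of $\Sec R$ (see, e.g., \cite{Ver01}).  Remove this strict transform and the preimage of $\Sing\Pi$ from $W'$.  This leaves an open set $U$ whose complement has codimension at least two.

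Let $\cE$ be the variety of pairs consisting of a point of $U$ and a member of $|2H-E_R|$ singular at that point.  It is a $\PP^6$-bundle over $U$.  The image of such a member in $W$ is singular at the image $p\in W^\circ$ of the point.  So we have a morphism $\cE\to\cN$.

\begin{lem} \label{lem:good}
  The morphism $\cE\to\cN$ is good.  At a general point of $\cE$ we have $H^1(N_{R/Y})=0$.
\end{lem}

\begin{proof}
  We first work away from $E_R$.  Call $Y$ \emph{special} if it is singular at a point of $R$ or tangent to $G$ along $R$.  We show that the special members have codimension at least two in $\cE$.  Tangent spaces are regarded as linear subspaces of $\PP^5$.

  Suppose $x_0(p)\ne0$.  The fiber over $p$ contains the quadric cones with vertex $p$ that contain $R$.  Their differentials at $x\in R$ span the annihilator of the plane $\langle T_xR,p\rangle$.  On $T_x\Pi$ they span a space of dimension at least two, and of dimension three if $p\notin T_x\Pi$.  On $T_xG$ they are not all zero, unless $p\in T_xG$, which happens for at most two points $x$.  So the general member over $p$ is not special.  If $p$ is general, it lies on $T_x\Pi$ for only finitely many $x\in R$.  It lies on no $T_xG$, since $\Pi$ is not the secant cubic of $G$.  The derivatives along $G$ then generate $N_{R/G}^\vee(2H)=\cO(4)$, and so span a space of dimension at least two.  Thus the special members have codimension at least two in the general fiber.

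  Suppose $p$ is a general point of $V$.  The fiber contains the quadrics $x_0l$, where $l$ is a linear form with $l(p)=0$.  Their differentials on $\Pi$ have no common zero on $R$.  It also contains a cone over the smooth quadric surface through the projection of $R$ from $p$.  This gives a second independent differential at all $x$ with $p\notin T_x\Pi$.  So the general member is smooth along $R$.  A general $x_0l$ is not tangent to $G$ along $R$.  This proves the claim about special members.

  Now let $R$ vary.  The varieties $\cE$, with the parts over $E_R$ removed, fit together into an open subset of the relative Hilbert scheme over $\cN$.  By \eqref{eq:unobstructed}, it is smooth over $\cN$ outside codimension two.  Hence, for general $R$, the map $\cE\to\cN$ is good away from $E_R$.

  It remains to find one point of the irreducible divisor of $\cE$ over $E_R$ at which $Y\subseteq X_p$ is smooth.  Choose a general $x\in R$, and let $C_x$ be the cone over $R$ with vertex $x$.  It is a cone over a twisted cubic.  Since $V\ne\Sec R$, the set $C_x\cap\Pi$ is a curve.  It avoids $\Sing\Pi$, because a point outside $R$ lies on at most one secant or tangent line of $R$.

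  Let $Q$ be a general quadric cone with vertex $x$ containing $R$.  These cones cut out $C_x$.  At points of $C_x\cap\Pi$ other than $x$, their differentials on $\Pi$ span a space of dimension at least two.  So the divisor cut by $Q$ on $W$ is smooth away from $x$.  Its tangent cone at $x$ is a quadric surface in the $\PP^3$ of tangent directions to $\Pi$.  On the plane $x_0=0$ of this $\PP^3$, our cones cut out a plane section of the twisted cubic, which is finite and curvilinear.  So $Q$ restricts to a smooth conic there.  Since we may add any $x_0l$ with $l(x)=0$, the quadric surface is smooth too.  Thus $x$ is a node, and $Y\subseteq X_x$ is smooth.

  Choose a line on this quadric surface through the direction of $R$.  It does not lie in $x_0=0$.  In suitable local coordinates, $R=\{y_1=y_2=y_3=0\}$, the line is $\{y_1=y_2=0\}$, and the equation of the divisor is $ty_1+y_2y_3$ plus terms of higher order.  In the chart $y_1=y_3y_1'$, $y_2=y_3y_2'$ of $W'$, the strict transform is singular at the origin.  This point is not on the strict transform of $V$, so it lies in $U$.  It gives the required point of $\cE$.
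\end{proof}

On a smooth member, the cycle $R-h_1h_2|_Y$ is homologically trivial.  Its normal function and any $\varphi\in J_{7n,n}$ give a section $\varphi_\cE$ of a line bundle, as in Lemma~\ref{lem:degree}.  It is defined on the complement of a subset of codimension two in $\cE$.

\begin{prop} \label{prop:constant}
  Any two nonzero sections of the form $\varphi_\cE$ are proportional.
\end{prop}

\begin{proof}
  Let $T\subseteq\cE$ be a smooth projective curve that is good over $\cN$ and transverse to the preimage of $E_R$.  Put $\varepsilon=E_R\cdot T$.  The graph of $p$ meets $R\times T$ in $\varepsilon$ reduced points.  The strict transform $S_R\subseteq\cY$ of $R\times T$ is its blow-up at these points.  Let $e$ be the sum of the exceptional curves, so that $e^2=-\varepsilon$.

  Near each of these points, there are coordinates $(t,s,y_1,y_2,y_3)$ on $W\times T$ in which $R\times T$ is $\{y_1=y_2=y_3=0\}$ and the graph is $\{t=y_1-s=y_2=y_3=0\}$.  The equations of $S_R$ in $\cX$ are $y_1$, together with $y_2$ and $y_3$ divided by the equation of $E$.  So $c(N_{S_R/\cX})=c(N_R)(1-e)^2$, and
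  \[
    c(N_{S_R/\cY})=\frac{c(N_R)(1-e)^2}{1+2H+\xi-2e}=\frac{c(N_R)}{1+2H+\xi}\,(1+e^2).
  \]
  Comparing with \eqref{eq:self}, we get $S_R^2=6\xi-\varepsilon$.  On $\cY$ we also have $S_R\cdot h_1h_2=0$ and $(h_1h_2)^2=\xi$.  Hence $Z=S_R-h_1h_2$ has $Z^2=7\xi-\varepsilon$.  By Proposition~\ref{prop:moving}, the degree \eqref{eq:degree} is
  \begin{equation} \label{eq:key}
    n\big(7(10\xi-\eta)+(7\xi-\varepsilon)-(77\xi-8\eta)\big)=n(\eta-\varepsilon).
  \end{equation}

  Suppose $\varphi_\cE\ne0$.  Taking $T$ to be a general line in a general fiber of $\cE\to U$ gives degree zero.  So the divisor of $\varphi_\cE$ is the pullback of an effective divisor $D_\varphi$ on $W'$.  Next, let $\gamma\subseteq W'$ be a general complete intersection of very ample divisors, and let $T$ be a general complete intersection curve in $\cE|_\gamma$.  Then \eqref{eq:key} gives $D_\varphi\cdot\gamma=n(H-E_R)\cdot\gamma$.  Such curves $\gamma$ span $H_2(W',\Q)$, so $D_\varphi\in|n(H-E_R)|$.

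  This linear system has only one member.  To see this, identify both planes with the projective space of traceless $2\times2$ matrices, in such a way that $R$ is the diagonal conic of nilpotent matrices.  The four entries of the product $ab$ generate the ideal of $R$.  They define a morphism $\Bl_R(\PP^2\times\PP^2)\to\PP^3$.  Its fiber over a general $g$ is the irreducible curve of pairs $(a,ag)$ with $ag$ traceless.  So a section of $n(H-E_R)$ is the pullback of a form of degree $n$ on $\PP^3$.  This form has multiplicity $n$ at the images of $w_1,w_2,w_3$, which are three general points.  It is therefore a multiple of the $n$-th power of the equation of the plane through them.

  It follows that the ratio of two nonzero sections $\varphi_\cE$ is holomorphic outside codimension two.  It extends to $\cE$, descends to $U$, and extends to $W'$.  So it is constant.
\end{proof}

\subsection{Injectivity of restriction}

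Fix $R$.  Let $\cI_3$ be the irreducible variety of tuples $(w_1,\dotsc,w_4,Y)$, where the $w_i$ are general points of $\PP^2\times\PP^2$ and $Y\in|2L|$ is a smooth member containing $R$.  Each tuple gives a point $\AJ(R-h_1h_2|_Y)$ of $J(Y)$.

\begin{prop} \label{prop:injective}
  A nonzero $\varphi\in J_{7n,n}$ does not vanish identically on $\cI_3$.
\end{prop}

\begin{proof}
  Move the $w_i$ to standard position, so that $R$ varies in $X$.  By Lemma~\ref{lem:good}, $H^1(N_{R/Y})=0$ for a general pair $(Y,R)$.  So these pairs dominate $\PP^{15}$.  The curve $\pi(R)$ is a rational normal quartic, and $N_R(-L)=\cO\oplus\cO(-1)^{\oplus2}$.  By Lemma~\ref{lem:residue}\ref{item:AJ}, for general $Y$ the closure of the set of points $\AJ(R-h_1h_2|_Y)$ is a divisor $D_Y\subseteq J(Y)$.

  The surface $\pi(G)$ is a smooth projected Veronese surface, which lies on no quadric.  So $H^0(X,2L)\to H^0(G,\cO(4))$ is onto.  Hence, for general $(Y,R)$, we have $Y\cap G=R+R'$ with $R'$ a general conic of $G$.  Exchanging $R$ and $R'$ is a birational involution of the variety of pairs.  Since $G$ has class $h_1^2+h_1h_2+h_2^2$, the divisor $D_Y$ is invariant under
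  \[
    \sigma\colon x\mapsto\AJ(Z_0|_Y)-x.
  \]

  Suppose $\varphi\ne0$ vanishes on $D_Y$ for general $Y$.  Choose a very general line as in Proposition~\ref{prop:sweep}, with N\'eron model $\cJ\to\PP^1$ and cycle $Z$.  The $D_Y$ sweep out a $\sigma$-invariant divisor $D\subseteq\cJ$ on which $\tilde\varphi$ vanishes.  The section $P_Z^*\tilde\varphi$ is nonzero, and its line bundle has degree zero, so it vanishes nowhere.  By \eqref{eq:Jacobi}, the same holds for $P_{-Z}$.  Therefore
  \begin{equation} \label{eq:disjoint}
    \deg P_Z^*\cO(D)=\deg P_{-Z}^*\cO(D)=0.
  \end{equation}

  The generic fiber of $\cJ$ has Picard number one.  So $D$ is algebraically equivalent there to $d\Theta$ for some $d>0$.  Since $\sigma^*$ acts on $\Pic^0$ by inversion, we have $\cO(4D)\cong(\cB\otimes\sigma^*\cB)^d$ on the generic fiber.  The fibers of $\cJ$ are integral, so on $\cJ$ the two sides differ by a line bundle from $\PP^1$.  Lemma~\ref{lem:degree} now gives
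  \[
    4\deg P_{-Z}^*\cO(D)-4\deg P_Z^*\cO(D)=d\big((Z_0+Z)^2-(Z_0-Z)^2\big)=4d.
  \]
  This contradicts \eqref{eq:disjoint}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theo} \label{theo:rigidity}
  We have $\dim J_{7n,n}\le1$.
\end{theo}

\begin{proof}
  Let $\varphi,\varphi'\in J_{7n,n}$ be nonzero.  By Proposition~\ref{prop:injective}, their ratio is a nonzero meromorphic function on $\cI_3$.  By Proposition~\ref{prop:constant}, it depends only on $w_1,w_2,w_3$.  The construction is symmetric in the four points, so the ratio is independent of each of them.  It is therefore a constant $c$.  Applying Proposition~\ref{prop:injective} to $\varphi-c\varphi'$ gives $\varphi=c\varphi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main} and Corollary~\ref{cor:main}]
  If $k<7n$, then $J_{k,m}=0$ for all $m\ge n$, by Theorem~\ref{theo:slope}.  So $M_{k,n}=0$ by \eqref{eq:FJ}.  In particular, $M_{7n,n+1}=0$, and hence $M_{7n,n}\cong J_{7n,n}$.  This space has dimension at most one by Theorem~\ref{theo:rigidity}.

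  The $m$-canonical forms on a smooth projective model of $\cA_6$ embed in $M_{7m,m}$ \cite{Tai82,Mum83}.  So all plurigenera are at most one.  The bicanonical form of \cite{DSS21} shows that the even plurigenera are nonzero and that the slope $7$ is attained.
\end{proof}

\section{Future directions} \label{sec:future}

\subsection{The bicanonical divisor}

By Corollary~\ref{cor:main}, $\cA_6$ carries a unique bicanonical divisor.  Our proof does not say which abelian sixfolds lie on it.  It would be interesting to describe it geometrically, for instance on the Hurwitz space of \cite{ADFIO20}.  For comparison, the divisor of smallest slope is the Jacobian locus in $\cA_4$, and is a component of the Andreotti--Mayer divisor in $\cA_5$ \cite{FGSV14}.

\subsection{A minimal model}

The minimal model program predicts that $\cA_6$ is birational to a variety with terminal singularities and torsion canonical class, on which the bicanonical divisor is contracted.  We do not know whether such a model has a modular interpretation.

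\begin{thebibliography}{ADFIO20}

\bibitem[ADFIO20]{ADFIO20} V.~Alexeev, R.~Donagi, G.~Farkas, E.~Izadi, and A.~Ortega. The uniformization of the moduli space of principally polarized abelian 6-folds. \emph{J. Reine Angew. Math.}, 761, 2020.

\bibitem[Bea77]{Bea77} A.~Beauville. Vari\'et\'es de Prym et jacobiennes interm\'ediaires. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 10, 1977.

\bibitem[CKS20]{CKS20} I.~Cheltsov, A.~Kuznetsov, and C.~Shramov. Coble fourfold, $\mathfrak{S}_6$-invariant quartic threefolds, and Wiman--Edge sextics. \emph{Algebra Number Theory}, 14, 2020.

\bibitem[Cle83]{Cle83} C.~H. Clemens. Double solids. \emph{Adv. in Math.}, 47, 1983.

\bibitem[Don84]{Don84} R.~Donagi. The unirationality of $\mathcal{A}_5$. \emph{Ann. of Math. (2)}, 119, 1984.

\bibitem[DSS21]{DSS21} M.~Dittmann, R.~Salvati~Manni, and N.~R. Scheithauer. Harmonic theta series and the Kodaira dimension of $\mathcal{A}_6$. \emph{Algebra Number Theory}, 15, 2021.

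\bibitem[FGSV14]{FGSV14} G.~Farkas, S.~Grushevsky, R.~Salvati~Manni, and A.~Verra. Singularities of theta divisors and the geometry of $\mathcal{A}_5$. \emph{J. Eur. Math. Soc.}, 16, 2014.

\bibitem[FM94]{FM94} W.~Fulton and R.~MacPherson. A compactification of configuration spaces. \emph{Ann. of Math. (2)}, 139, 1994.

\bibitem[Fre83]{Fre83} E.~Freitag. \emph{Siegelsche Modulfunktionen}. Springer, 1983.

\bibitem[Ful98]{Ful98} W.~Fulton. \emph{Intersection theory}. Springer, second edition, 1998.

\bibitem[FV16]{FV16} G.~Farkas and A.~Verra. The universal abelian variety over $\mathcal{A}_5$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 49, 2016.

\bibitem[GM88]{GM88} M.~Goresky and R.~MacPherson. \emph{Stratified Morse theory}. Springer, 1988.

\bibitem[Hai90]{Hai90} R.~Hain. Biextensions and heights associated to curves of odd genus. \emph{Duke Math. J.}, 61, 1990.

\bibitem[KP99]{KP99} S.~Kleiman and R.~Piene. Enumerating singular curves on surfaces. In \emph{Algebraic geometry: Hirzebruch 70}, Contemp. Math. 241. Amer. Math. Soc., 1999.

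\bibitem[MM83]{MM83} S.~Mori and S.~Mukai. The uniruledness of the moduli space of curves of genus 11. In \emph{Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016. Springer, 1983.

\bibitem[Mum83]{Mum83} D.~Mumford. On the Kodaira dimension of the Siegel modular variety. In \emph{Algebraic geometry---open problems}, Lecture Notes in Math. 997. Springer, 1983.

\bibitem[Sai96]{Sai96} M.~Saito. Admissible normal functions. \emph{J. Algebraic Geom.}, 5, 1996.

\bibitem[Sav20]{Sav20} A.~Savage. Affine wreath product algebras. \emph{Int. Math. Res. Not. IMRN}, 2020. arXiv:1709.02998.

\bibitem[Tai82]{Tai82} Y.-S. Tai. On the Kodaira dimension of the moduli space of abelian varieties. \emph{Invent. Math.}, 68, 1982.

\bibitem[Ver84]{Ver84} A.~Verra. A short proof of the unirationality of $\mathcal{A}_5$. \emph{Indag. Math.}, 46, 1984.

\bibitem[Ver01]{Ver01} P.~Vermeire. Some results on secant varieties leading to a geometric flip construction. \emph{Compositio Math.}, 125, 2001.

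\bibitem[Wel81]{Wel81} G.~E. Welters. \emph{Abel--Jacobi isogenies for certain types of Fano threefolds}. Mathematical Centre Tracts 141, Amsterdam, 1981.

\bibitem[Zuc79]{Zuc79} S.~Zucker. Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric. \emph{Ann. of Math. (2)}, 109, 1979.

\end{thebibliography}

\end{document}
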